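\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{theoremY}{Theorem Y}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Prime denominators on planar curves]{Khintchine's theorem with prime denominators on planar curves}
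\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi$ be non-increasing. We prove that almost every or almost no point $(y_1,y_2)$ of a $C^3$ nondegenerate planar curve lies within $\psi(p)/p$ of a rational point with denominator $p$ for infinitely many primes $p$, according as $\sum_p\psi(p)^2$ diverges or converges. This settles, for such curves and prime denominators, a problem of Baier and Ghosh. On the curves $(x,x^\tau)$ we can also make one numerator prime when $\psi(p)=p^{-1/2}(\log p)^{2+\ve}$, which improves the bound $p^{-1/2+\ve}$ recently obtained by Jiang.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how well a typical point of a planar curve can be approximated by rational points whose denominator is prime. We do so for every $C^3$ \emph{nondegenerate} curve $\cC\subset\R^2$, that is, for every $C^3$ curve whose curvature is non-zero almost everywhere with respect to arc length.

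Write $\langle y\rangle$ for the distance from $y\in\R$ to the nearest integer, and let $p$ always denote a prime. For a non-increasing function $\psi:\N\to(0,\infty)$, the set of interest is
\[
W(\psi):=\big\{(y_1,y_2)\in\R^2:\ \max\{\langle py_1\rangle,\langle py_2\rangle\}<\psi(p)\ \text{for infinitely many }p\big\}.
\]
By a theorem of Gallagher \cite{Gal}, $W(\psi)$ is null or of full measure in $\R^2$ according as
\begin{equation}\label{series}
\sum_p\psi(p)^2
\end{equation}
converges or diverges. Criteria of this type in which the numerators are prime as well were found by Harman \cite{Har} on the line and by Jones \cite{Jon} in $\R^n$.

When the denominators are unrestricted, nondegenerate planar curves obey the same law as the plane. The divergence half of this statement is due to Beresnevich, Dickinson and Velani \cite{BDV}, and the convergence half to Vaughan and Velani \cite{VV}. Both proofs count the rational points near the curve with all denominators in a range taken together, and so say nothing about a set of denominators of density zero.

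Approximation by primes on curves was first studied by Harman and Jones \cite{HJ}. They showed that, for $\tau>1$ and almost every $x>0$, the system
\begin{equation}\label{HJ}
0<px-a<\psi(p),\qquad 0<px^\tau-b<\psi(p)
\end{equation}
has infinitely many solutions in primes $p,a,b$ when $\psi(p)=p^{-3/16+\ve}$. Baier and Ghosh \cite{BG} considered the analogous system on irrational lines, with $b$ an arbitrary integer; see also \cite{Ji1}. In \cite[\S6]{BG} they raised the problem of proving Khintchine type theorems on manifolds under primality restrictions, which they spelt out for lines. Very recently Jiang \cite{Ji2} reached $\psi(p)=p^{-1/2+\ve}$ in \eqref{HJ} with $p$ and $a$ prime, and with all three variables prime under the Density Hypothesis. For the parabola, the convergence half of the expected law for $W(\psi)$ is contained in a theorem of Huang \cite{Hu1}. We know of no nondegenerate curve for which the divergence half has been established. We prove both halves for all $C^3$ nondegenerate planar curves.

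\begin{theorem}\label{main}
Let $\cC$ be a $C^3$ nondegenerate planar curve and let $\psi$ be non-increasing. If \eqref{series} converges, then almost no point of $\cC$ belongs to $W(\psi)$. If \eqref{series} diverges, then almost every point of $\cC$ belongs to $W(\psi)$.
\end{theorem}

For example, almost every point of $\cC$ satisfies
\[
\max\{\langle py_1\rangle,\langle py_2\rangle\}<(p\log\log p)^{-1/2}
\]
for infinitely many primes, and this becomes false if $\log\log p$ is raised to any power greater than $1$. In \S\ref{sec5} we use the same method to replace Jiang's factor $p^\ve$ by $(\log p)^{2+\ve}$.

As in Harman's work \cite{Har}, we combine an asymptotic count of the approximations with a sieve upper bound for their overlaps. On a curve both steps meet an obstacle. For the count, the critical distance $q^{-3/2}$ is far smaller than what can be handled for an individual denominator $q$. We deal with this through the mean square estimate stated below. For the overlaps, a given point of the curve typically has too few approximations of a given height to be sieved. We therefore sieve on average along the curve, by lifting Yang's effective equidistribution theorem \cite{Yang} to congruence covers of the space of lattices.

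\subsection{A mean square estimate}

Let $I$ be a compact interval and let $f$ be $C^3$ on a neighbourhood of $I$, with $f''\neq0$ on $I$. Fix a smooth function $\omega\ge0$ with compact support in the interior of $I$. For a Schwartz function $w$, $q\in\N$ and $0<\delta\le1$, put
\[
N_q(w,\delta):=\sum_{a,b\in\Z}\omega\Big(\frac aq\Big)\,w\Big(\frac{qf(a/q)-b}{\delta}\Big).
\]
This is a smoothed count of the rational points with denominator $q$ within $\delta/q$ of the graph of $f$.

\begin{theorem}\label{variance}
For any $\ve>0$, $Q\ge2$ and $Q^{-5/6}\le\delta\le1$ we have
\[
\sum_{q\le Q}\Big|N_q(w,\delta)-\delta q\int\omega\int w\Big|^2\ll\delta^{1/5}Q^{2+\ve},
\]
where the implied constant depends only on $f$, $I$, $\omega$, $w$ and $\ve$.
\end{theorem}

\begin{remark}
By the Cauchy--Schwarz inequality, in the same range of $\delta$,
\begin{equation}\label{primecount}
\sum_{Q\le p<2Q}N_p(w,\delta)=\delta\int\omega\int w\sum_{Q\le p<2Q}p+O\big(\delta^{1/10}Q^{3/2+\ve}\big).
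\end{equation}
The sum of the primes on the right is $\asymp Q^2/\log Q$. Hence \eqref{primecount} is an asymptotic formula for $\delta\ge Q^{-\lambda}$ with any fixed $\lambda<5/9$. What matters for Theorem~\ref{main} is that $5/9>1/2$.
\end{remark}

\section{Preliminaries}

\subsection{Notation and standing assumptions}

We write $e(y)=e^{2\pi iy}$ and $\widehat w(\xi)=\int w(y)e(-\xi y)\,dy$. The Lebesgue measure of $E\subset\R$ is $|E|$. Throughout, $f$, $I$ and $\omega$ are as in Theorem~\ref{variance}, and
\[
C_0:=2+2\max_I|f'|.
\]
For $y\in f'(I)$, let $x_y\in I$ be the solution of $f'(x_y)=y$ and put
\[
f^*(y):=f(x_y)-yx_y,\qquad \Omega(y):=\omega(x_y)\,|f''(x_y)|^{-1/2}\ge0 .
\]
Both functions are extended by zero outside $f'(I)$. For $k,l\in\Z$ define
\[
F_q(k,l):=q\int\omega(x)\,e\big(q(kf(x)-lx)\big)\,dx .
\]
If $k\ne0$, let $\theta_{k,l}:=kf^*(l/k)$ and $\zeta_k:=e(\sgn(kf'')/8)$.

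Let $G=\SL_3(\R)$ and $\Gamma=\SL_3(\Z)$, and let $\Gamma(D)$ be the principal congruence subgroup of level $D$. Its index in $\Gamma$ is at most $D^8$. Let $m_D$ be the invariant probability measure on $X_D:=G/\Gamma(D)$. We identify $X:=X_1$ with the space of unimodular lattices in $\R^3$, and write $\lambda_1$ for the length of a shortest non-zero lattice vector. An element $Y\in\mathfrak{sl}_3(\R)$ acts on functions on $X_D$ by $Y\Phi(y)=\frac{d}{ds}\Phi(\exp(sY)y)|_{s=0}$. We let $\|\Phi\|_\ell$ be the sum of the supremum norms of all derivatives of $\Phi$ of order at most $\ell$ in a fixed basis of $\mathfrak{sl}_3(\R)$. Finally, put
\[
u(y_1,y_2):=\begin{bmatrix}1&0&y_1\\0&1&y_2\\0&0&1\end{bmatrix},\qquad
g_Q(x):=\diag(Q^{1/2},Q^{1/2},Q^{-1})\,u(f(x),x).
\]
Integer vectors will be written as $\bv=(-b,-a,q)^\top$. Then
\begin{align}
g_Q(x)\bv&=\big(Q^{1/2}(qf(x)-b),\ Q^{1/2}(qx-a),\ q/Q\big)^\top,\label{gv}\\
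g_Q(x+s)&=u\big(Q^{3/2}(f(x+s)-f(x)),\,Q^{3/2}s\big)\,g_Q(x).\label{shift}
\end{align}

\subsection{Auxiliary lemmas}

The first lemma is a form of van der Corput's $B$-process. We include the proof because $f$ is only $C^3$.

\begin{lemma}\label{phase}
For all $q\ge1$ and $k\neq0$,
\[
\sum_{l\in\Z}\Big|F_q(k,l)-\zeta_k\Big(\frac q{|k|}\Big)^{1/2}\Omega\Big(\frac lk\Big)e(q\theta_{k,l})\Big|\ll\log(2q|k|),
\qquad \sum_{l\ne0}|F_q(0,l)|\ll1 .
\]
\end{lemma}

\begin{proof}
If $l\neq0$ and $|l|\ge C_0|k|$, then $|kf'-l|\ge|l|/2$ on $I$, and two integrations by parts give $F_q(k,l)\ll q^{-1}l^{-2}$. This proves the second estimate and reduces the first to $O(|k|)$ values of $l$. By conjugation we may assume that $k>0$. Let $\iota=\sgn f''$. Taking $\lambda=qk$ and $y=l/k$, it suffices to show that
\begin{equation}\label{sp}
\int\omega(x)e\big(\lambda(f(x)-yx)\big)dx=e(\iota/8)\lambda^{-1/2}\Omega(y)e(\lambda f^*(y))+O(\lambda^{-1}\log2\lambda)
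\end{equation}
uniformly for $\lambda\ge1$ and $|y|\le C_0$.

If $y\notin f'(I)$, then $|f'-y|\gg1$ on the support of $\omega$, and one integration by parts gives \eqref{sp}. Otherwise, for $x\in I$ let
\[
P_1(x)=\iota\int_0^1f''(x_y+t(x-x_y))\,dt,\qquad P_2(x)=2\iota\int_0^1(1-t)f''(x_y+t(x-x_y))\,dt .
\]
These functions are $\gg1$ and are bounded in $C^1$, uniformly in $y$. Put $s=(x-x_y)P_2(x)^{1/2}$. Then $f(x)-yx=f^*(y)+\iota s^2/2$ and $ds/dx=P_1P_2^{-1/2}$. Hence the integral in \eqref{sp} equals
\[
e(\lambda f^*(y))\int_{-S}^Sh(s)\,e(\iota\lambda s^2/2)\,ds,
\]
where $S\ge1$ is fixed, $h$ is bounded in $C^1$ and $h(0)=\Omega(y)$. Replacing $h(s)$ by $h(0)$ gives the main term of \eqref{sp} with error $O(\lambda^{-1})$. In the remainder, the range $|s|\le\lambda^{-1/2}$ contributes $O(\lambda^{-1})$. On $|s|>\lambda^{-1/2}$ we integrate by parts. Since $(h(s)-h(0))/s$ is bounded and has derivative $O(1/|s|)$, this range contributes $O(\lambda^{-1}\log2\lambda)$.
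\end{proof}

The next estimate is due to Vaughan and Velani. It follows from \cite[Theorem~3]{VV} and the monotonicity of the left hand side in $\Delta$.

\begin{lemma}\label{VV}
For $\ve>0$, $U\ge1$ and $0<\Delta\le1$,
\[
\#\{(q,a,b)\in\Z^3:\ 1\le q\le U,\ a/q\in I,\ |qf(a/q)-b|\le\Delta\}\ll\Delta U^2+U^{1+\ve}.
\]
\end{lemma}

We also need a classical majorant principle; compare \cite[Chapter~7]{Mon}.

\begin{lemma}\label{majorant}
Let $\theta_n$ be finitely many real numbers, let $|c_n|\le C_n$ and let $L\in\N$. Then
\[
\sum_{1\le q\le Q}\Big|\sum_nc_ne(q\theta_n)\Big|^2\ll\Big(1+\frac QL\Big)\sum_{|q|<L}\Big|\sum_nC_ne(q\theta_n)\Big|^2 .
\]
\end{lemma}

\begin{proof}
Let $q_0\in\Z$. Expanding the square and using that the Fej\'er kernel is non-negative gives
\[
\sum_{|q|<L}\Big(1-\frac{|q|}L\Big)\Big|\sum_nc_ne((q_0+q)\theta_n)\Big|^2\le\sum_{|q|<L}\Big(1-\frac{|q|}L\Big)\Big|\sum_nC_ne(q\theta_n)\Big|^2 .
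\]
Now cover $[1,Q]$ by $O(1+Q/L)$ intervals $[q_0-L/2,q_0+L/2]$.
\end{proof}

The only input from sieve theory is the following property of Selberg's weights; see \cite[\S6.5]{IK}.

\begin{lemma}\label{selberg}
For each $z\ge2$ there are real numbers $\rho_d$ $(1\le d\le z)$ with $\rho_1=1$ and $|\rho_d|\le1$ such that the periodic function
\[
\mathfrak s_z(n):=\Big(\sum_{d\mid n,\ d\le z}\rho_d\Big)^2
\]
has mean value at most $1/\log z$. In particular, $\mathfrak s_z(p)=1$ for every prime $p>z$.
\end{lemma}

Our last lemma is a congruence version of the mean value formulae of Siegel \cite{Sie} and Rogers \cite{Rog}. Related formulae can be found in \cite{GKY}. An asterisk on a sum will mean that it is taken over linearly independent tuples of integer vectors.

\begin{lemma}\label{rogers}
Let $s\in\{1,2\}$. Let $V\ge0$ be a function on $(\Z^3)^s$ that is periodic modulo $D$ and has mean value $\overline V$. Then for every non-negative $h\in C_c(\R^{3s})$,
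\[
\int_{X_D}\ \sideset{}{^*}\sum_{\bv_1,\dots,\bv_s}V(\bv_1,\dots,\bv_s)\,h(g\bv_1,\dots,g\bv_s)\,dm_D(g)=\overline V\int h .
\]
\end{lemma}

\begin{proof}
For $V=1$ this is the theorem of Siegel and Rogers. In general, the left hand side is therefore the integral of $h$ against a $G$-invariant measure dominated by $\max V$ times Lebesgue measure. As $G$ is transitive on independent $s$-tuples in $\R^3$, this measure equals $c(V)$ times Lebesgue measure for some constant $c(V)$. Replace $h$ by $T^{-3s}h(\cdot/T)$ and let $T\to\infty$. For each $g$ the integrand tends to $\overline V\int h$, because only $o(T^{3s})$ of the tuples of size $O(T)$ are dependent. By Fatou's lemma, $c(V)\ge\overline V$. The same inequality for $\max V-V$ gives $c(V)\le\overline V$.
\end{proof}

\subsection{A result of Yang}

For smooth curves the following theorem is due to Yang \cite[Corollary~1.6]{Yang}. We use the version for $C^3$ curves and bounded test functions given by Datta and Jana \cite[Theorem~2]{DJ}, in the case of equal weights.

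\begin{theoremY}
Let $f$ be $C^3$ near $x_0$, with $f''(x_0)\ne0$. For every compact interval $I$ in a sufficiently small neighbourhood of $x_0$ there are $\ell\in\N$ and $\eta>0$ such that
\[
\int_J\Psi(g_Q(x)\Gamma)\,dx=|J|\int_X\Psi\,dm_1+O\big(Q^{-\eta}\|\Psi\|_\ell\big)
\]
uniformly over $Q>1$, subintervals $J\subset I$, and $\Psi\in C^\ell(X)$ with $\|\Psi\|_\ell<\infty$.
\end{theoremY}

We call $I$ \emph{admissible} if $f''\neq0$ on $I$, the conclusion of Theorem~Y holds for $I$, and $I$ contains no integer.

Matrix coefficients decay uniformly over all unitary representations of $G$ that have no non-zero invariant vector. See \cite[Theorem~1.1]{Oh}, and \cite[\S3]{KS} for the passage to smooth vectors. Thus, after increasing $\ell$, there is $\alpha\in(0,1)$ such that
\begin{equation}\label{mixing}
\Big|\int_{X_D}\Phi(gy)\Phi(y)\,dm_D(y)\Big|\ll\|g\|^{-\alpha}\|\Phi\|_\ell^2\qquad(g\in G)
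\end{equation}
for every smooth real $\Phi$ of mean zero on $X_D$. Neither $\alpha$ nor the implied constant depends on $D$.

\section{Proof of Theorem~\ref{variance}}

For coefficients $c=(c_{k,l})$ satisfying
\begin{equation}\label{coeff}
|c_{k,l}|\ll(1+\delta|k|)^{-3},
\end{equation}
define
\[
\cE_q(c):=\sum_{(k,l)\ne(0,0)}c_{k,l}F_q(k,l).
\]
Poisson summation, first in $b$ and then in $a$, gives
\begin{equation}\label{poisson}
N_q(w,\delta)=\delta q\int\omega\int w+\delta\,\cE_q(c),\qquad\text{where }c_{k,l}=\widehat w(\delta k).
\end{equation}
Hence Theorem~\ref{variance} is a special case of the following proposition.

\begin{proposition}\label{key}
Let $\ve>0$, $Q\ge2$ and $Q^{-5/6}\le\delta\le1$. If \eqref{coeff} holds, then
\[
\sum_{q\le Q}|\cE_q(c)|^2\ll\delta^{-9/5}Q^{2+\ve}.
\]
\end{proposition}

The idea is that the frequencies $\theta_{k,l}$ do not depend on $q$. Lemma~\ref{majorant} therefore moves the problem to much smaller denominators, where it can be read again as a count of rational points near the curve. Passing back and forth between a manifold and its dual is also the basis of Huang's work \cite{Hu2}.

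\begin{proof}
We may assume that $\ve<1/2$. By Lemma~\ref{phase}, for any $q\ge1$, any $0<\delta\le1$ and any $c$ satisfying \eqref{coeff},
\begin{equation}\label{dual}
\cE_q(c)=q^{1/2}\sum_{k\ne0}\zeta_k|k|^{-1/2}\sum_lc_{k,l}\,\Omega(l/k)\,e(q\theta_{k,l})+O\big(\delta^{-1}\log(2q/\delta)\big).
\end{equation}
For each $k$, only $O(|k|)$ values of $l$ contribute.

\medskip
\noindent\textbf{Step 1: a single denominator.} For $0<\Delta\le1$ let
\[
A_q(\Delta):=\sum_{|qf(a/q)-b|\le\Delta}\omega(a/q),
\]
the sum being over $a,b\in\Z$. Use \eqref{poisson} with $w\ge1_{[-1,1]}$ and estimate \eqref{dual} trivially. This gives $A_q(\Delta)\ll\Delta q+(q/\Delta)^{1/2}$. Since $A_q$ is non-decreasing, we may replace $\Delta$ by $\max\{\Delta,q^{-1/3}\}$ and obtain van der Corput's bound
\begin{equation}\label{vdC}
A_q(\Delta)\ll\Delta q+q^{2/3}.
\end{equation}

\medskip
\noindent\textbf{Step 2: small denominators.} Fix a complex valued Schwartz function $w_0$ such that $\widehat w_0$ is non-negative, supported in $[1/2,3]$ and at least $1$ on $[1,2]$. For $K\ge1$ put $L=\lceil K^{6/5}\rceil$ and
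\[
T_K(q):=\sum_{k\ge1}\sum_l\widehat w_0(k/K)\,k^{-1/2}\,\Omega(l/k)\,e(q\theta_{k,l}).
\]
We claim that
\begin{equation}\label{short}
\sum_{|q|<L}|T_K(q)|^2\ll K^{3+\ve}.
\end{equation}
We have $T_K(0)\ll K^{3/2}$ and $T_K(-q)=\overline{T_K(q)}$, so it is enough to consider $1\le q<L$. Apply \eqref{poisson} and \eqref{dual} with $w=w_0$ and $\delta=1/K$. Since $\int w_0=0$, we get
\[
|T_K(q)|\ll Kq^{-1/2}\big(|N_q(w_0,1/K)|+\log2K\big).
\]
Let $\Delta=K^{\ve-1}$. The rapid decay of $w_0$ gives $N_q(w_0,1/K)\ll A_q(\Delta)+1$, and \eqref{vdC} gives $A_q(\Delta)\ll q^{2/3}$ for $q<L$. By Lemma~\ref{VV} and partial summation,
\[
\sum_{1\le q<L}\frac{A_q(\Delta)^2}q\ll\sum_{1\le q<L}q^{-1/3}A_q(\Delta)\ll\Delta L^{5/3}+L^{2/3+\ve}\ll K^{1+\ve}.
\]
This proves \eqref{short}.

\medskip
\noindent\textbf{Step 3: large denominators.} For $K=1,2,4,\dots$ let
\[
S_K(q):=\sum_{K\le k<2K}\sum_lc_{k,l}\,k^{-1/2}\,\Omega(l/k)\,e(q\theta_{k,l}).
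\]
The coefficients of $S_K$ are bounded in modulus by $O((1+\delta K)^{-3})$ times those of $T_K$, which are non-negative. By Lemma~\ref{majorant} and \eqref{short},
\[
\sum_{q\le Q}|S_K(q)|^2\ll(1+\delta K)^{-6}(Q+K^{6/5})K^{9/5+\ve}.
\]
We sum over $K$ by Minkowski's inequality. Since $\delta^{-6/5}\le Q$, the result is
\[
\sum_{q\le Q}\Big|\sum_KS_K(q)\Big|^2\ll Q\,\delta^{-9/5-\ve}.
\]
The terms with $k<0$ obey the same bound, because $\theta_{-k,-l}=-\theta_{k,l}$. Hence \eqref{dual} gives
\[
\sum_{q\le Q}|\cE_q(c)|^2\ll Q^2\delta^{-9/5-\ve}+Q\delta^{-2}(\log Q)^2\ll\delta^{-9/5}Q^{2+\ve}.\qedhere
\]
\end{proof}

\section{Sieving rational points}

Throughout this section $I$ is admissible, and $\ell,\eta,\alpha$ are as in Theorem~Y and \eqref{mixing}. Put
\[
\sigma_0:=\min\Big\{\frac12,\ \frac{\eta}{2\ell+3}\Big\}.
\]
Functions on $X_D$ will be viewed as functions on $G$.

\subsection{Equidistribution in congruence covers}

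The translated curve is almost invariant under a long piece of a unipotent flow, and its lift to $X_D$ can be concentrated by at most the degree of the cover. A variance argument in the style of Venkatesh \cite[\S3]{Ven} turns these two facts into equidistribution.

\begin{proposition}\label{cover}
Let $D\in\N$, $Q>1$ and $1\le M\le Q^{\sigma_0}$. For every smooth real $\Phi$ on $X_D$ with $\|\Phi\|_\ell<\infty$, every $h\in C^1(I)$ and every interval $J\subset I$,
\begin{multline*}
\int_Jh(x)\Phi(g_Q(x))\,dx=\int_Jh\int_{X_D}\Phi\,dm_D\\
+O\Big(\|\Phi\|_\ell\big(D^4M^{-\alpha/2}\|h\|_\infty+MQ^{-3/2}\|h'\|_\infty\big)\Big).
\end{multline*}
The implied constant depends only on $f$ and $I$.
\end{proposition}

\begin{proof}
We may assume that $\Phi$ has mean zero and that $Q$ is large. For $0\le t\le M$, replacing $g_Q(x)$ by $g_Q(x+tQ^{-3/2})$ changes the left hand side by
\[
O\big(MQ^{-3/2}(\|h\|_\infty+\|h'\|_\infty)\|\Phi\|_0\big).
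\]
Since $MQ^{-3/2}\le M^{-1}$, it is enough to prove that
\begin{equation}\label{window}
\int_I\Big|\frac1M\int_0^M\Phi\big(g_Q(x+tQ^{-3/2})\big)\,dt\Big|\,dx\ll D^4M^{-\alpha/2}\|\Phi\|_\ell .
\end{equation}

Partition $I$ into $O(M^2)$ intervals $I'$ of length at most $M^{-2}$. For each $I'$ fix a value $\xi$ of $f'$ on $I'$, and put
\[
\Phi_\xi(g):=\frac1M\int_0^M\Phi(u(t\xi,t)g)\,dt .
\]
By \eqref{shift} and Taylor's formula, for $x\in I'$ the inner average in \eqref{window} differs from $\Phi_\xi(g_Q(x))$ by
\[
O\big((M^{-1}+M^2Q^{-3/2})\|\Phi\|_1\big)=O(M^{-1}\|\Phi\|_1).
\]
Define a function on $X$ by
\[
\Psi(g):=\sum_{\gamma\in\Gamma/\Gamma(D)}\Phi_\xi(g\gamma)^2\ \ge\ \Phi_\xi(g)^2 .
\]
We have $\|u(t\xi,t)\|\gg1+|t|$, so \eqref{mixing} gives
\[
\int_X\Psi\,dm_1=[\Gamma:\Gamma(D)]\int_{X_D}\Phi_\xi^2\,dm_D\ll D^8M^{-\alpha}\|\Phi\|_\ell^2 .
\]
Also $\|\Ad u(t\xi,t)\|\ll M^2$ for $0\le t\le M$, whence $\|\Psi\|_\ell\ll D^8M^{2\ell}\|\Phi\|_\ell^2$. Applying Theorem~Y on each $I'$ and summing, we obtain
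\[
\sum_{I'}\int_{I'}\Phi_\xi(g_Q(x))^2dx\ll D^8\|\Phi\|_\ell^2\big(M^{-\alpha}+M^{2\ell+2}Q^{-\eta}\big)\ll D^8M^{-\alpha}\|\Phi\|_\ell^2 .
\]
Now \eqref{window} follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{From counting to full measure}

The next theorem shows that a lower bound of the expected order for the number of approximations already forces full measure. The parameter $r$ is the number of coordinates required to be prime.

\begin{theorem}\label{transfer}
Let $r\in\{1,2\}$, $B\ge1$, $\beta>0$ and $\cJ\subset\N$. For $j\in\cJ$ let $Q_j=2^j$ and $\delta_j>0$, and put
\[
\kappa_j:=Q_j\delta_j^2,\qquad \mu_j:=\kappa_jj^{-r}.
\]
Assume that $j^{-B}\le\kappa_j\le j^B$ and $\sum_{j\in\cJ}\mu_j=\infty$. Let $\cR_j$ be a set of integer vectors $\bv=(-b,-a,q)^\top$ such that
\begin{equation}\label{Rj}
Q_j\le q<2Q_j,\qquad a/q\in I,\qquad|qf(a/q)-b|\le\delta_j,
\end{equation}
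where $q$ is prime and, if $r=2$, so is $a$. Suppose that for every interval $J\subset I$ and all sufficiently large $j\in\cJ$, depending on $J$,
\begin{equation}\label{lower}
\#\{\bv\in\cR_j:\ a/q\in J\}\ge\beta|J|\,\delta_jQ_j^2j^{-r}.
\end{equation}
Then almost every $x\in I$ lies in infinitely many of the intervals
\[
E_\bv:=\Big(\frac aq,\ \frac aq+\frac{\delta_j}{Q_j}\Big)\qquad(j\in\cJ,\ \bv\in\cR_j).
\]
\end{theorem}

We first set up the proof. Indices $i,j$ will be large elements of $\cJ$, we write $g_j=g_{Q_j}$, and $c>0$ is a small constant which may change from line to line. Note that $\mu_j\ge j^{-B-2}$. For $\bv\in\cR_j$ and $x\in E_\bv\cap I$ we have
\begin{equation}\label{inEv}
0<qx-a<C_0\delta_j,\qquad|qf(x)-b|<C_0\delta_j .
\end{equation}
Fix $\varphi,\varphi_*\in C_c^\infty(\R)$ with values in $[0,1]$, such that $\varphi=1$ on $[-C_0,C_0]$, while $\varphi_*=1$ on $[1,2]$ and $\varphi_*$ is supported in $[1/2,3]$. Define
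\[
\phi_j(y):=\varphi(\kappa_j^{-1/2}y_1)\,\varphi(\kappa_j^{-1/2}y_2)\,\varphi_*(y_3),\qquad
\cS_j(g):=\sum_{\bv\in\Z^3}\phi_j(g\bv).
\]
Then $\int\phi_j\ll\kappa_j$. By \eqref{gv} and \eqref{inEv},
\begin{equation}\label{major}
1_{E_\bv}(x)\le\phi_j(g_j(x)\bv)\qquad(\bv\in\cR_j,\ x\in I).
\end{equation}

As $\cS_j$ is unbounded, we cut off the cusp. Let $R_j=j^{2B+2}$. Convolving the indicator function of $\{\lambda_1\ge1/(2R_j)\}$ with a fixed bump function on $G$ gives a smooth $\chi_j:X\to[0,1]$ such that
\[
\chi_j=1\ \text{ if }\lambda_1\ge1/R_j,\qquad\chi_j=0\ \text{ if }\lambda_1<1/(4R_j),\qquad\|\chi_j\|_\ell\ll1 .
\]
A lattice in the support of $\chi_j$ has at most $j^{O(1)}$ points in the support of $\phi_j$, and the derivatives of $\phi_j$ of order at most $\ell$ are bounded by $j^{O(1)}$. Hence, uniformly over all $\Lambda\subset\Z^3$,
\begin{equation}\label{norms}
\Big\|\,g\mapsto\chi_j(g)\sum_{\bv\in\Lambda}\phi_j(g\bv)\Big\|_\ell\ll j^{O(1)}.
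\end{equation}
We shall estimate the first two moments of
\[
Z_j(x):=\chi_j(g_j(x))\sum_{\bv\in\cR_j}1_{E_\bv}(x)
\]
on an arbitrary compact interval $J$ in the interior of $I$.

\begin{lemma}\label{first}
For all large $j$, depending on $J$, we have $\int_JZ_j\ge\frac12\beta|J|\mu_j$.
\end{lemma}

\begin{proof}
Apply \eqref{lower} to the interval concentric with $J$ of length $\frac34|J|$. For large $j$ this gives $\sum_{\bv\in\cR_j}|E_\bv\cap J|\ge\frac34\beta|J|\mu_j$. Choose $\omega\ge1_J$. By \eqref{major}, it remains to show that
\begin{equation}\label{cusp}
\int\omega(x)\,\big((1-\chi_j)\cS_j\big)(g_j(x))\,dx=o(\mu_j).
\end{equation}

Write $Q=Q_j$ and $\delta=\delta_j$, and let $c_{k,l}=\widehat\varphi(\delta k)\widehat\varphi(-\delta l)$. Poisson summation in $a$ and $b$ gives
\[
\int\omega(x)\cS_j(g_j(x))\,dx=\delta^2\sum_q\varphi_*(q/Q)\Big(\widehat\varphi(0)^2\int\omega+\frac{\cE_q((c_{k,l}))}q\Big).
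\]
By Proposition~\ref{key}, the terms involving $\cE_q$ contribute $O(\delta^{11/10}Q^{1/2+\ve})$, which is $O(Q^{-1/20+2\ve})$. Therefore
\begin{equation}\label{total}
\int\omega(x)\cS_j(g_j(x))\,dx=\int\omega\int\phi_j+O(2^{-cj}).
\end{equation}
By Siegel's formula, $\int\phi_j=\int_X\cS_j\,dm_1$. Next apply Proposition~\ref{cover} with $D=1$, $M=Q^{\sigma_0}$, $h=\omega$ and $\Phi=\chi_j\cS_j$. Using \eqref{norms} and subtracting the result from \eqref{total}, we find that the integral in \eqref{cusp} equals
\[
\int\omega\int_X(1-\chi_j)\cS_j\,dm_1+O(2^{-cj}).
\]

The support of $\phi_j$ lies in a ball about the origin of radius $T\asymp j^{B/2}$. In this ball a lattice has at most $\sum_{0<|\bw|\le T}(2T/|\bw|)^2$ dependent pairs of non-zero points, the sum being over lattice vectors $\bw$. The formulae of Siegel and Rogers thus give $\int_X\cS_j^2\,dm_1\ll T^6$ and $m_1\{\lambda_1<1/R_j\}\ll R_j^{-3}$. By the Cauchy--Schwarz inequality,
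\[
\int_X(1-\chi_j)\cS_j\,dm_1\ll T^3R_j^{-3/2}\ll j^{-B-3}=o(\mu_j).\qedhere
\]
\end{proof}

\begin{lemma}\label{second}
There is a constant $C$, independent of $J$, such that
\[
\int_JZ_iZ_j\le C|J|\big(\mu_i\mu_j+1_{i=j}\,\mu_j\big)
\]
whenever $j\ge i$ and $i$ is large enough in terms of $J$.
\end{lemma}

\begin{proof}
Put
\[
\sigma_1:=\frac{\alpha\sigma_0}{6\ell},\qquad z_j:=2^{\alpha\sigma_1j/400}.
\]
Define $\nu_j(\bv):=\mathfrak s_{z_j}(q)$ if $r=1$, and $\nu_j(\bv):=\mathfrak s_{z_j}(q)\,\mathfrak s_{z_j}(a)$ if $r=2$. Since $0\notin I$, both $q$ and $|a|$ exceed $z_j$ on $\cR_j$. By Lemma~\ref{selberg}, $\nu_j$ is non-negative, equals $1$ on $\cR_j$, and has mean value $\overline{\nu}_j\ll j^{-r}$. In particular,
\begin{equation}\label{mean}
\overline\nu_j\int\phi_j\le C_1\mu_j
\end{equation}
for a constant $C_1$ independent of $J$.

On expanding the squares, $\nu_j$ becomes a sum of at most $z_j^4$ \emph{terms}. Each term is a number of modulus at most $1$ times the indicator function of a lattice
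\[
\Lambda=\{\bv:\ d\mid q,\ d'\mid a\},\qquad d,d'\le z_j^2 .
\]
Such a lattice is preserved by $\Gamma(dd')$. We shall apply Proposition~\ref{cover} to each term at its own level. We then add up the main terms on one common cover, where positivity allows us to remove the cutoffs and use Lemma~\ref{rogers}.

Let
\[
h_j(x):=\chi_j(g_j(x))\sum_{\bv}\nu_j(\bv)\phi_j(g_j(x)\bv),
\]
so that $Z_j\le h_j$ on $I$. Carry out the above procedure with $D\le z_j^4$ and $M=2^{\sigma_1j}$. By \eqref{norms} and \eqref{mean}, for every non-negative $h\in C^1(I)$,
\begin{equation}\label{single}
\int_Jh\,h_j\le C_1\mu_j\int_Jh+O\Big(j^{O(1)}z_j^{20}\big(2^{-\alpha\sigma_1j/2}\|h\|_\infty+2^{\sigma_1j-3j/2}\|h'\|_\infty\big)\Big).
\end{equation}
Taking $h=1$ shows that, for large $j$,
\begin{equation}\label{upperfirst}
\int_JZ_j\le\int_Jh_j\le2C_1|J|\mu_j .
\end{equation}
As in \cite{KSW}, we now distinguish between distant and nearby indices.

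\medskip
\noindent\textbf{Case 1:} $j-i>\sigma_1j$. By \eqref{norms} and \eqref{shift},
\[
\|h_i\|_\infty\ll j^{O(1)}z_j^4,\qquad\|h_i'\|_\infty\ll j^{O(1)}z_j^4\,2^{3i/2}.
\]
Take $h=h_i$ in \eqref{single}. The error term is
\[
\ll j^{O(1)}z_j^{24}\big(2^{-\alpha\sigma_1j/2}+2^{-\sigma_1j/2}\big)\ll2^{-cj}.
\]
Together with \eqref{upperfirst}, this gives $\int_JZ_iZ_j\le2C_1^2|J|\mu_i\mu_j+O(2^{-cj})$.

\medskip
\noindent\textbf{Case 2:} $0\le j-i\le\sigma_1j$. Every vector in $\cR_i\cup\cR_j$ is primitive, because $q$ is prime and $a/q\notin\Z$. As $q>0$, two distinct such vectors are linearly independent. Moreover, $\cR_i\cap\cR_j=\emptyset$ when $i\ne j$. We have $g_i(x)=\mathsf d\,g_j(x)$, where $\mathsf d$ is diagonal and $\|\Ad\mathsf d\|\ll2^{3\sigma_1j/2}$. Hence, by \eqref{major},
\[
Z_i(x)Z_j(x)\le1_{i=j}Z_j(x)+\Theta(g_j(x)),
\]
where
\[
\Theta(g):=\chi_i(\mathsf dg)\chi_j(g)\sideset{}{^*}\sum_{\bv,\bw}\nu_i(\bv)\nu_j(\bw)\,\phi_i(\mathsf dg\bv)\,\phi_j(g\bw).
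\]
Expanding $\nu_i$ and $\nu_j$ expresses $\Theta$ as a sum of at most $z_j^8$ functions $\Phi$, each defined on some $X_D$ with $D\le z_j^8$. The argument for \eqref{norms} shows that
\[
\|\Phi\|_\ell\ll j^{O(1)}\|\Ad\mathsf d\|^\ell\ll j^{O(1)}2^{\alpha\sigma_0j/4}.
\]
Apply Proposition~\ref{cover} to each $\Phi$, with $h=1$ and $M=2^{\sigma_0j}$. The total error is
\[
\ll j^{O(1)}z_j^{40}\,2^{-\alpha\sigma_0j/4}\ll2^{-cj}.
\]
The main terms add up to $|J|\int\Theta\,dm_{D_0}$, where $D_0$ is a common multiple of the levels. By Lemma~\ref{rogers} with $s=2$ and \eqref{mean}, this is at most $C_1^2|J|\mu_i\mu_j$. The diagonal term is bounded by \eqref{upperfirst}.

\medskip
In both cases the error $O(2^{-cj})$ is at most $|J|\mu_i\mu_j$ once $i$ is large, since $\mu_i\mu_j\ge j^{-2B-4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
Let $n$ be large in terms of $J$, and choose $n'$ so that $\Sigma:=\sum_{n\le j\le n'}\mu_j\ge1$. Put $Z=\sum_{n\le j\le n'}Z_j$. By Lemmas~\ref{first} and~\ref{second} and the Cauchy--Schwarz inequality,
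\[
|\{x\in J:Z(x)>0\}|\ge\frac{(\int_JZ)^2}{\int_JZ^2}\ge\frac{\beta^2|J|^2\Sigma^2/4}{C|J|(\Sigma^2+\Sigma)}\ge\frac{\beta^2}{8C}|J| .
\]
Letting $n\to\infty$, we see that the points lying in infinitely many $E_\bv$ occupy at least a proportion $\beta^2/(8C)$ of $J$. This proportion does not depend on $J$. By Lebesgue's density theorem, these points have full measure in $I$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

The set $W(\psi)$ is symmetric in the two coordinates. Up to a null set, $\cC$ is a countable union of arcs, each of which becomes the graph of a function $f$ over an admissible interval $I$ after possibly interchanging the coordinates. It suffices to treat one such graph. By Chebyshev's estimates and the monotonicity of $\psi$, the series \eqref{series} converges if and only if
\begin{equation}\label{dyadic}
\sum_{j\ge1}2^j\psi(2^j)^2/j
\end{equation}
does.

\medskip
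\noindent\textbf{Convergence.} Let $J$ be a compact interval in the interior of $I$. Put $Q=2^j$ and $\delta=\max\{\psi(Q),Q^{-11/20}\}$, so that $\delta\le1$ for large $j$. Suppose that $x\in J$ satisfies $|px-a|<\psi(p)$ and $|pf(x)-b|<\psi(p)$, where $Q\le p<2Q$. Then
\[
|x-a/p|<\delta/Q,\qquad|pf(a/p)-b|\le C_0\delta .
\]
Use \eqref{primecount} with $w\ge1_{[-C_0,C_0]}$ and with $\omega=1$ on a neighbourhood of $J$. Since $11/20<5/9$, there are $O(\delta Q^2/j)$ such triples $(p,a,b)$. The corresponding $x$ therefore form a set of measure
\[
\ll Q\delta^2/j\le2^j\psi(2^j)^2/j+2^{-j/10}.
\]
This is summable, and the Borel--Cantelli lemma applies.

\medskip
\noindent\textbf{Divergence.} We apply Theorem~\ref{transfer} with $r=1$ and
\[
\delta_j=\min\big\{\psi(2^{j+1})/C_0,\ (j2^{-j})^{1/2}\big\}.
\]
Then $\mu_j=\min\{C_0^{-2}2^j\psi(2^{j+1})^2/j,\,1\}$, and $\sum\mu_j=\infty$ because \eqref{dyadic} diverges. The sum still diverges over $\cJ=\{j:\mu_j\ge j^{-2}\}$, and on $\cJ$ we have $j^{-1}\le\kappa_j\le j$.

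Let $\cR_j$ consist of all solutions of \eqref{Rj} with $q$ prime. Given $J$, choose $0\le\omega\le1_J$ with $\int\omega\ge|J|/2$, and $0\le w\le1_{[-1,1]}$ with $\int w\ge1$. Then \eqref{primecount} gives \eqref{lower} with an absolute constant $\beta$. By Theorem~\ref{transfer} and \eqref{inEv}, for almost every $x\in I$ there are infinitely many $j$ for which some prime $p\in[2^j,2^{j+1})$ satisfies
\[
\max\{\langle px\rangle,\langle pf(x)\rangle\}<C_0\delta_j\le\psi(2^{j+1})\le\psi(p).
\]
This completes the proof.\qed

\begin{remark}
Formula \eqref{primecount} holds with any set of integers in place of the primes. Hence Theorem~\ref{main} remains true, with the same proof, if $p$ is confined to a set of primes that has $\gg Q/\log Q$ elements in $[Q,2Q)$ for all large $Q$. The primes in a reduced residue class are an example.
\end{remark}

\section{Further improvements}\label{sec5}

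On the power curves of Harman and Jones, the variables in $qf(a/q)=q^{1-\tau}a^\tau$ separate. This makes it possible to verify \eqref{lower} with $r=2$ and to sharpen the unconditional theorem of \cite{Ji2}.

\begin{theorem}\label{power}
Let $\tau>1$, $\ve>0$ and $\psi(p)=p^{-1/2}(\log p)^{2+\ve}$. For almost every $x>0$, the system \eqref{HJ} has infinitely many solutions with $p$ and $a$ prime and $b\in\N$.
\end{theorem}

We use two known estimates. The first is the double large sieve of Bombieri and Iwaniec \cite[Lemma~2.4]{BI}. For finite families of real numbers $|\xi_m|\le U$ and $|\upsilon_n|\le V$, and coefficients $c_m,c'_n$ of modulus at most $1$, it states that
\begin{equation}\label{dls}
\Big|\sum_{m,n}c_mc_n'e(\xi_m\upsilon_n)\Big|^2\ll(1+UV)B_1B_2 .
\end{equation}
Here $B_1$ counts the pairs $(m,m')$ with $|\xi_m-\xi_{m'}|\le1/V$, and $B_2$ counts the pairs $(n,n')$ with $|\upsilon_n-\upsilon_{n'}|\le1/U$. The second is a spacing lemma of Fouvry and Iwaniec \cite[Lemma~1]{FI}. For $K,Q\ge1$ and $\Delta>0$, the number of integers $K\le k,k'<2K$ and $Q\le q,q'<2Q$ with $|k/k'-(q'/q)^{1-\tau}|<\Delta$ is
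\begin{equation}\label{spacing}
\ll KQ\log(2KQ)+\Delta K^2Q^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{power}]
Let $f(x)=x^\tau$ and let $I\subset(0,\infty)$ be admissible. Put $Q=2^j$ and $\delta=\delta_j=Q^{-1/2}j^{2+\ve/2}$, so that $\kappa_j=j^{4+\ve}$. Let $\cR_j$ consist of the solutions of \eqref{Rj} in which $q$ and $a$ are prime and $qf(a/q)-b>0$. As $f$ is increasing, \eqref{inEv} shows that for large $j$ every $x\in E_\bv\cap I$ satisfies \eqref{HJ} with $p=q$. By Theorem~\ref{transfer}, it is enough to prove \eqref{lower} with $r=2$.

Let $J=[x_1,x_2]\subset I$. Split $[Q,2Q)$ into $\lceil2x_1/|J|\rceil$ equal intervals $[q_1,q_2)$, and with each of them associate the box
\[
q_1\le q<q_2,\qquad q_2x_1\le a\le q_1x_2 .
\]
In each box $a/q\in J$, and the range of $a$ has length at least $Q|J|/2$. By the prime number theorem, for large $j$ the boxes together contain at least $|J|Q^2/(3j^2)$ pairs of primes $(q,a)$.

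Fix a smooth $w$ with $0\le w\le1_{(0,1)}$ and $\int w\ge1/2$. For the prime pairs in one box, Poisson summation gives
\begin{equation}\label{twoprimes}
\sum_{q,a}\sum_bw\Big(\frac{q^{1-\tau}a^\tau-b}\delta\Big)=\delta\sum_k\widehat w(\delta k)\sum_{q,a}e(kq^{1-\tau}a^\tau).
\end{equation}
Summed over the boxes, the terms with $k=0$ contribute at least
\begin{equation}\label{mainterm}
\tfrac16|J|\,\delta Q^2j^{-2}=\tfrac16|J|\,Q^{3/2}j^{\ve/2}.
\end{equation}

For $K\le k<2K$ we apply \eqref{dls} to the numbers $kq^{1-\tau}$ and $a^\tau$, with $U\asymp KQ^{1-\tau}$ and $V\asymp Q^\tau$. By \eqref{spacing} with $\Delta\asymp1/(KQ)$, we have $B_1\ll KQ\log(2KQ)$. The pairs counted by $B_2$ satisfy $|a-a'|\ll1$, and $a$ is prime, so $B_2\ll Q/\log Q$. Negative $k$ are treated by conjugation. Summing over $K=1,2,4,\dots$, the terms of \eqref{twoprimes} with $k\neq0$ contribute
\[
\ll\delta\sum_K(1+\delta K)^{-2}KQ^{3/2}\Big(\frac{\log2KQ}{\log Q}\Big)^{1/2}\ll Q^{3/2}.
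\]
The number of boxes depends only on $J$, so the total error is negligible in comparison with \eqref{mainterm}. Thus \eqref{lower} holds with $\beta=1/7$.
\end{proof}

\begin{remark}
Unlike Theorem~\ref{main}, Theorem~\ref{power} is not an exact criterion. Theorem~\ref{main} shows that the power of the logarithm cannot be taken negative, but we do not determine its optimal value. Nor do we treat the case in which $b$ is prime as well.
\end{remark}

\end{document}
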